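# Uniqueness in interior tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interior problem of tomography. A function is supported in a convex set $K$ in the plane, and its line integrals are known only for the lines that meet a region of interest $U$. For two discs the solution is not unique. Boman conjectured that uniqueness fails for all convex domains with $U$ compactly contained in $K$.

We disprove this conjecture and determine exactly when it holds. The interior problem is uniquely solvable if and only if no ellipse lies between $U$ and $K$. More precisely, the region in which the data leave the function undetermined is the union of all such ellipses. The proof rests on a characterization that applies to arbitrary incomplete data: the support of a sinogram is the spectrum of a pencil of self-adjoint operators. When uniqueness holds, we also give a reconstruction formula.

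## 1. Interior tomography: Introduction, Organization and Notations

### 1.1. Introduction

Interior data occur when the detector is narrower than the object, or when the beam is collimated in order to reduce the dose. The measurements are modelled by the Radon transform
$$\mathcal Rf(\theta,s)=\int_{x_1\cos\theta+x_2\sin\theta=s}f(x)\,\mathrm dS(x).$$
The unknown $f$ is supported in a given convex set $K\subset\mathbb R^2$, and $\mathcal Rf$ is available only on the lines that meet an open convex set $U$.

If $U$ and $K$ are concentric discs and $U$ is the smaller one, there are smooth radial functions $f\ne0$ with vanishing data [16, Sec. VI.4]. An affine change of variables gives such functions whenever an ellipse fits strictly between $U$ and $K$. The known uniqueness theorems therefore use more information. They assume that $U$ reaches outside $K$ [12], that $f$ is known on an open part of $U$ [8, 15], or that $f$ is piecewise polynomial in $U$ [20].

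It has been expected that such information is always needed. Boman formulated this as follows; see [6] and the survey [2].

**Conjecture (Boman).** *Let $D_0$ and $D$ be bounded convex domains in the plane with $\overline{D_0}\subset D$. Then there is a nonzero $f\in C_c^\infty(D)$ whose integral vanishes over every line that meets $D_0$.*

A natural approach is to mollify a distribution whose Radon transform is carried by the tangent lines of a convex curve between $D_0$ and $D$. Boman proved that such distributions exist only for ellipses [6, 7]. This rules out the approach, but it does not decide the conjecture, which allows $\mathcal Rf$ to occupy a band of positive width. To our knowledge the conjecture has remained open, even for two squares.

Our method has a parallel in Frikel's treatment of limited angle tomography [11]. He uses the Fourier slice theorem to show that curvelets with frequencies outside a wedge are annihilated by the data. This separates the unknown into a visible and an invisible part. A similar wedge appears on the other side of the transform. The slice theorem confines every sinogram to a wedge of frequencies, so weights with frequencies outside that wedge are annihilated by every sinogram. We then use one further fact: the weights on one side of the wedge form an *algebra*.

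With this tool we will

1. decide for which pairs $(U,K)$ the interior problem is uniquely solvable,
2. find the exact region in which the data determine $f$,
3. reconstruct $f$ whenever it is unique,
4. give a uniqueness criterion for general sets of missing lines.

### 1.2. Organization of this paper

Section 2 introduces the algebra of invisible weights. In Section 3 it yields a short counterexample to the conjecture. The main results are stated and proved in Section 4, and Section 5 applies them to reconstruction. Section 6 discusses consequences and related work. Section 7 contains examples.

### 1.3. Notation

We write $u_\theta=(\cos\theta,\sin\theta)$ and $Z=(\mathbb R/2\pi\mathbb Z)\times\mathbb R$. The points $(\theta,s)$ and $(\theta+\pi,-s)$ of $Z$ describe the same line. Functions invariant under this involution are called *even*, and invariant sets and measures are called *symmetric*. The lines meeting a set $X$ form the set
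$$Z_X=\{(\theta,s): s\in u_\theta\cdot X\}.$$

For a compactly supported distribution $f$, the projection $\mathcal R_\theta f$ is the push-forward of $f$ under $x\mapsto u_\theta\cdot x$. With $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,\mathrm dx$, the Fourier slice theorem reads
$$\widehat{\mathcal R_\theta f}(\sigma)=\hat f(\sigma u_\theta).\tag{1}$$
We also use the support theorem [13, Ch. I]: if $X$ is compact and convex and $\operatorname{supp}\mathcal R_\theta f\subset u_\theta\cdot X$ for all $\theta$, then $\operatorname{supp}f\subset X$.

Throughout, $U$ is open, bounded and convex, $K$ is compact and convex, and both are nonempty. The *missing lines* form the compact symmetric set $S=Z_K\setminus Z_U$. The kernel of the interior problem is
$$\mathcal N(U,K)=\{f\in\mathcal D'(\mathbb R^2):\ \operatorname{supp}f\subset K,\ \ \mathcal R_\theta f=0\text{ on }u_\theta\cdot U\text{ for all }\theta\}.$$

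An *ellipse* is a set $c+M^{1/2}\{|x|\le1\}$ with $M$ positive definite. A bounded sequence of ellipses that all contain a fixed disc has a subsequence converging to an ellipse in the Hausdorff metric.

## 2. Invisible weights in the sinogram domain

### 2.1. The invisible algebra

Consider the two even functions
$$z=e^{2i\theta},\qquad y=se^{i\theta}$$
on $Z$. Their products are the atoms $z^ay^k=s^ke^{il\theta}$ with $l=k+2a$. We set
$$\mathcal P=\operatorname{span}\{z^ay^k:a\in\mathbb Z,\ k\ge0\},\qquad \mathcal A=\operatorname{span}\{z^ay^k:a\ge1,\ k\ge0\}.$$
Thus $\mathcal A$ is spanned by the atoms with $l>k$, which lie outside the wedge $|l|\le k$. It is closed under products and under multiplication by $z$ and $y$.

The next lemma is one half of the classical Helgason–Ludwig consistency conditions [13].

**Lemma 2.1.** *If $f\in L^1(\mathbb R^2)$ has compact support, then $\int_Z\Psi\,\mathcal Rf\,\mathrm d\theta\,\mathrm ds=0$ for all $\Psi\in\mathcal A$.*

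**Proof.** Differentiating (1) $k$ times at $\sigma=0$ gives
$$\int s^k\,\mathcal R_\theta f(s)\,\mathrm ds=\int(u_\theta\cdot x)^kf(x)\,\mathrm dx.\tag{2}$$
This is a trigonometric polynomial in $\theta$ of degree at most $k$. Its integral against $e^{il\theta}$ vanishes for $l>k$. ∎

**Lemma 2.2.** *On every compact symmetric subset of $Z$, the space $\mathcal P$ is uniformly dense in the continuous even functions.*

**Proof.** The algebra $\mathcal P$ contains the constants. It is closed under conjugation, because $\bar z=z^{-1}$ and $\bar y=z^{-1}y$. The pair $(z,y)$ determines $(\theta,s)$ up to the involution. Apply the Stone–Weierstrass theorem on the quotient. ∎

### 2.2. Suppression of the missing lines

Because $\mathcal A$ is an algebra, its elements can be exponentiated. We call $\Psi\in\mathcal A$ a *quenching weight* for $(U,K)$ if $\operatorname{Re}\Psi\le-1$ on $S$.

Put $\zeta=x_1+ix_2$ and $r=\max_K|x|$. For $j,k\ge0$ and $n=j+k$, let
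$$M_{jk}(f)=\int\zeta^j\bar\zeta^kf\,\mathrm dx,\qquad c_{jk}=\frac{2^n}{2\pi}\binom nj^{-1}.$$

**Proposition 2.3.** *Let $\Psi$ be a quenching weight and let $f\in L^1$ be supported in $K$. Then, for all $\tau>0$,*
$$\Big|M_{jk}(f)-c_{jk}\int_{Z_U}y^nz^{-k}\big[1-(1-e^{\tau\Psi})^{k+1}\big]\,\mathcal Rf\,\mathrm d\theta\,\mathrm ds\Big|\le2^{n+k+1}r^ne^{-\tau}\|f\|_{L^1}.\tag{3}$$
*In particular, the interior data determine $f$.*

**Proof.** We have $u_\theta\cdot x=(\zeta e^{-i\theta}+\bar\zeta e^{i\theta})/2$ and $y^nz^{-k}=s^ne^{i(j-k)\theta}$. Hence (2) gives
$$M_{jk}(f)=c_{jk}\int_Zy^nz^{-k}\,\mathcal Rf\,\mathrm d\theta\,\mathrm ds.$$
The function $1-e^{\tau\Psi}$ is $z$ times an entire function of $(z,y)$. So $y^nz^{-k}(1-e^{\tau\Psi})^{k+1}$ is a locally uniform limit of elements of $\mathcal A$. By Lemma 2.1, we may insert the square bracket of (3) into the last integral without changing its value.

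The difference in (3) is therefore $c_{jk}$ times the corresponding integral over $S$. On $S$ the bracket has modulus at most $2^{k+1}e^{-\tau}$, and $|y|\le r$. Since $\|\mathcal Rf\|_{L^1(Z)}\le2\pi\|f\|_{L^1}$, this proves (3). Letting $\tau\to\infty$ recovers all moments of $f$, and these determine $f$. ∎

## 3. A first counterexample

### 3.1. Concentric squares

For squares, a quenching weight can be written down directly.

**Theorem 3.1.** *Let $K=[-1,1]^2$ and $U=(-a,a)^2$ with $1/\sqrt2<a\le1$. If $f\in L^1$ is supported in $K$ and $\mathcal Rf=0$ on $Z_U$, then $f=0$.*

**Proof.** With $h(\theta)=|\cos\theta|+|\sin\theta|$, the missing set is $S=\{ah(\theta)\le|s|\le h(\theta)\}$. Let $F_N\ge0$ be the Fejér kernel, normalized to have mean one, and put
$$\mu(\theta)=F_N(4\theta)-F_N(4\theta-\pi).$$
All frequencies of $\mu$ are nonzero multiples of $4$. Hence $\mu=\operatorname{Re}p(z)$ for a polynomial $p$ divisible by $z^2$. On $S$ we have
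$$\mu(\theta)s^2\le m(\theta):=h(\theta)^2\big(F_N(4\theta)-a^2F_N(4\theta-\pi)\big).$$
The function $h$ has period $\pi/2$. As $N\to\infty$, the mean value $m_0$ of $m$ therefore tends to
$$h(0)^2-a^2h(\pi/4)^2=1-2a^2<0.$$
Fix $N$ with $m_0<0$.

The function $m_0-m$ is continuous and $\pi$-periodic, and it has mean zero. So there is a polynomial $q$ with $q(0)=0$ and $|\operatorname{Re}q(z)-(m_0-m)|<|m_0|/2$. The weight
$$\Psi=p(z)s^2+q(z)=p(z)z^{-1}y^2+q(z)$$
belongs to $\mathcal A$ and satisfies $\operatorname{Re}\Psi<m_0/2$ on $S$. A positive multiple of $\Psi$ is a quenching weight, and Proposition 2.3 applies. ∎

### 3.2. General sets & Limitations of the direct approach

Theorem 3.1 already disproves the conjecture. Its weight, however, is even in $s$ and is tailored to central symmetry. The argument also says nothing about pairs for which uniqueness fails. To treat general sets, we let $\mathcal A$ act on a Hilbert space instead of searching for a particular weight.

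## 4. Characterization of the kernel of the interior Radon transform

We call an ellipse $E$ *admissible* if $U\subset E\subset K$, and we define the *invisible region*
$$K_U^{\mathrm{inv}}=\bigcup\{E: E\text{ is an admissible ellipse}\}.$$
The three main statements come first. Their proofs take up the rest of the section.

**Theorem 4.1.** *The set $K_U^{\mathrm{inv}}$ is compact and convex, and*
$$\bigcup_{f\in\mathcal N(U,K)}\operatorname{supp}f=K_U^{\mathrm{inv}}.$$
*In particular, $\mathcal N(U,K)=\{0\}$ if and only if there is no admissible ellipse.*

**Corollary 4.2.** *Let $D_0$ and $D$ be bounded convex domains. There is a nonzero $f\in C_c^\infty(D)$ with $\mathcal Rf=0$ on $Z_{D_0}$ if and only if some ellipse $E$ satisfies $D_0\subset E\subset D$. For a given $D$, Boman's conjecture holds for all $D_0$ if and only if $\overline D$ is an ellipse.*

Both results rest on a description of the supports of sinograms. A *pencil* is a pair $A=(A_1,A_2)$ of bounded self-adjoint operators on a nonzero complex Hilbert space. We write
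$$A_\theta=A_1\cos\theta+A_2\sin\theta,\qquad\Sigma(A)=\{(\theta,s):s\in\operatorname{spec}A_\theta\}.$$
The set $\Sigma(A)$ is compact and symmetric.

**Theorem 4.3.**

(a) *For every nonzero $f\in C_c(\mathbb R^2)$ there is a pencil $A$ with $\operatorname{supp}\mathcal Rf=\Sigma(A)$.*

(b) *For every pencil $A$ and every open set $\Omega\supset\Sigma(A)$ there is a nonzero $f\in C_c^\infty(\mathbb R^2)$ with $\operatorname{supp}\mathcal Rf\subset\Omega$.*

We begin with the construction of the pencil.

**Lemma 4.4.** *Let $\nu\ne0$ be a finite positive symmetric measure on $Z$ with compact support. Let $G\in L^2(\nu)$ be even and nonzero $\nu$-almost everywhere, and suppose that*
$$\int\Psi G\,\mathrm d\nu=0\qquad\text{for all }\Psi\in\mathcal A.$$
*Then there is a pencil $A$ with $\Sigma(A)=\operatorname{supp}\nu$.*

**Proof.** Let $L^2_{\mathrm{ev}}$ be the space of even functions in $L^2(\nu)$. Let $V$ and $Y$ denote multiplication by $z$ and $y$ on this space. Then $V$ is unitary, $Y$ is bounded and commutes with $V$, and
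$$Y^*=V^{-1}Y.\tag{4}$$
The closure $\mathcal M$ of $\mathcal A$ in $L^2_{\mathrm{ev}}$ is invariant under $V$ and $Y$. Put
$$H=\mathcal M\ominus V\mathcal M,\qquad\mathcal M_\infty=\bigcap_{n\ge0}V^n\mathcal M.$$
The Wold decomposition gives $\mathcal M=\mathcal M_\infty\oplus\bigoplus_{n\ge0}V^nH$.

*Step 1: $V$ is a bilateral shift.* The space $\mathcal M_\infty$ is invariant under $V$, $V^{-1}$ and $Y$. If $\varphi\in\mathcal M_\infty$, then $p\varphi\in\mathcal M$ for every $p\in\mathcal P$, and hence $\int p\varphi G\,\mathrm d\nu=0$. By Lemma 2.2, the symmetric measure $\varphi G\nu$ is zero. Since $G\ne0$ almost everywhere, $\varphi=0$. Thus $\mathcal M_\infty=\{0\}$.

The union of the spaces $V^{-n}\mathcal M$ contains $\mathcal P$, which is dense in $L^2_{\mathrm{ev}}$. Therefore
$$L^2_{\mathrm{ev}}=\bigoplus_{n\in\mathbb Z}V^nH.$$
In particular, $H\ne\{0\}$.

*Step 2: $Y$ has only two Fourier coefficients.* Let $P_H$ be the orthogonal projection onto $H$, and put $Y_n=P_HV^{-n}Y|_H$. Then $Ye=\sum_nV^nY_ne$ for $e\in H$. Since $YH\subset\mathcal M$, we have $Y_n=0$ for $n<0$. By (4),
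$$Y_n^*=P_HY^*V^n|_H=P_HV^{n-1}Y|_H=Y_{1-n}.$$
Hence $Y_1=Y_0^*$, and $Y_n=0$ for $n>1$. Write $2Y_0=A_1+iA_2$ with $A_1,A_2$ self-adjoint. Then
$$Y_0+e^{2i\theta}Y_1=e^{i\theta}A_\theta.$$

*Step 3: identification of the spectrum.* Define a unitary map $W:L^2_{\mathrm{ev}}\to L^2((0,\pi);H)$ by $W(V^ne)=\pi^{-1/2}e^{2in\theta}e$. It carries $V$ to multiplication by $e^{2i\theta}$ and $Y$ to multiplication by $e^{i\theta}A_\theta$. So, for $\Phi\in\mathcal P$, it carries multiplication by $\Phi(\theta,s)$ to multiplication by the operator $\Phi(\theta,A_\theta)$.

We apply Lemma 2.2 on $\operatorname{supp}\nu\cup\Sigma(A)$. It shows that the same is true for every continuous even $\Phi$, and that $\theta\mapsto\Phi(\theta,A_\theta)$ is norm continuous. Consequently, $\Phi$ vanishes on $\operatorname{supp}\nu$ if and only if $\Phi(\theta,A_\theta)=0$ for all $\theta$. By the spectral theorem, this means that $\Phi$ vanishes on $\Sigma(A)$. Both sets are compact and symmetric, so they are equal. ∎

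**Proof of Theorem 4.3.** (a) The function $\mathcal Rf$ is continuous and even, and it is nonzero by (1). Let $\nu$ be Lebesgue measure on $\{\mathcal Rf\ne0\}$ and let $G=\mathcal Rf$. By Lemma 2.1, the hypotheses of Lemma 4.4 hold.

(b) We use the Weyl calculus of Anderson [4]. Fix a unit vector $e$ and consider the entire function $\xi\mapsto\langle e^{-i\xi\cdot A}e,e\rangle$ on $\mathbb C^2$. By the Lie product formula, its modulus is at most $\exp\|\operatorname{Im}\xi\cdot A\|$. By the Paley–Wiener–Schwartz theorem, it is the Fourier transform of a compactly supported distribution $g$, and $\hat g(0)=1$.

By (1), $\mathcal R_\theta g$ is the spectral measure of $A_\theta$ with respect to $e$. It is therefore supported in $\operatorname{spec}A_\theta$. Take for $f$ the convolution of $g$ with a mollifier of sufficiently small support. ∎

We now turn to ellipses, which are conveniently described by quadratic forms. Consider the three-dimensional space of real affine functions $\ell(x)=t+v\cdot x$, and its subsets
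$$\Lambda_K^+=\{\ell:\ell\ge0\text{ on }K\},\qquad\Lambda_U=\{\ell:v\ne0\text{ and }\ell\text{ has a zero in }U\}.$$
We call a real quadratic form $B$ on this space *admissible* if $B\ge0$ on $\Lambda_K^+$ and $B<0$ on $\Lambda_U$. Convex combinations of admissible forms are admissible.

To the ellipse $E=c+M^{1/2}\{|x|\le1\}$ we associate the form
$$B_E(\ell)=\ell(c)^2-v\cdot Mv.$$
For $\ell\ne0$, this is negative exactly when $\ell$ has a zero in $\operatorname{int}E$. It is positive exactly when $\ell$ has no zero in $E$.

**Lemma 4.5.** *The admissible forms are precisely the forms $\kappa B_E$ with $\kappa>0$ and $E$ an admissible ellipse.*

**Proof.** If $E$ is admissible, then $U\subset\operatorname{int}E$ and $E\subset K$, so $B_E$ is admissible.

Conversely, let $B$ be admissible. The constant function $1$ is an interior point of $\Lambda_K^+$. Suppose that $B(1)=0$. Then $1$ is a local minimum of $B$, so $B(\ell+\tau)=B(\ell)$ for all $\ell$ and all $\tau\in\mathbb R$. For $\ell\in\Lambda_U$ and large $\tau$, this contradicts admissibility. Hence $\kappa=B(1)>0$.

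Completing the square gives
$$B(\ell)=\kappa\big((t+c\cdot v)^2-v\cdot Mv\big)$$
for a point $c$ and a symmetric matrix $M$. For each $v\ne0$, some choice of $t$ gives $\ell\in\Lambda_U$. So $M$ is positive definite, and $B=\kappa B_E$ for an ellipse $E$.

Every line meeting $U$ meets $\operatorname{int}E$, which implies $U\subset E$. Every line missing $K$ misses $\operatorname{int}E$, which implies $E\subset K$. ∎

**Lemma 4.6.** *The set $K_U^{\mathrm{inv}}$ is compact and convex.*

**Proof.** A limit of admissible ellipses is admissible. Compactness therefore follows from the last remark of Section 1.3.

Let $E_1,E_2$ be admissible, and let $x$ lie on a segment joining a point of $E_1$ to a point of $E_2$. Suppose that $B_{E_1}(\ell)>0$ and $B_{E_2}(\ell)>0$. Then $\ell$ has a constant strict sign on each of the two ellipses. Both contain $U$, so the signs agree, and $\ell(x)\ne0$. Hence the cone
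$$\{(B_{E_1}(\ell),B_{E_2}(\ell)):\ell(x)=0\}$$
does not meet the open positive quadrant.

By Dines' theorem [9], the image of a real vector space under a pair of quadratic forms is convex. We can therefore separate this cone from the quadrant. This yields a convex combination $B$ of $B_{E_1}$ and $B_{E_2}$ with $B(\ell)\le0$ whenever $\ell(x)=0$. By Lemma 4.5, $B=\kappa B_E$ for an admissible ellipse $E$. Every line through $x$ meets $E$, so $x\in E$. ∎

The following lemma extracts ellipses from a pencil.

**Lemma 4.7.** *Let $A$ be a pencil with $\Sigma(A)\subset Z_K\setminus Z_U$. Then $K_U^{\mathrm{inv}}\ne\emptyset$, and $\operatorname{spec}A_\theta\subset u_\theta\cdot K_U^{\mathrm{inv}}$ for all $\theta$.*

**Proof.** Translating $U$ and $K$ corresponds to adding multiples of the identity to $A_1$ and $A_2$. We may thus assume that $0\in U$. For $\ell=t+v\cdot x$, put $\ell(A)=tI+v_1A_1+v_2A_2$. The hypothesis implies
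$$\ell(A)\ge0\ \text{ for }\ell\in\Lambda_K^+,\qquad\ell(A)\text{ is invertible for }\ell\in\Lambda_U.\tag{5}$$

*Step 1: a splitting of the Hilbert space.* Since $0\in U$, the operators $A_1$ and $A_2-\lambda A_1$ are invertible for all real $\lambda$. Hence $C=A_1^{-1}A_2$ has no real spectrum. Let $P_+$ and $P_-$ be its Riesz projections for the upper and the lower half-plane. Then $P_++P_-=I$ and $P_\pm P_\mp=0$.

The adjoint $P_\pm^*$ is the Riesz projection of $C^*$ for the opposite half-plane. Since $C^*=A_1CA_1^{-1}$, we obtain
$$P_\pm^*=A_1P_\mp A_1^{-1}.$$
In particular, both ranges $H_\pm=\operatorname{ran}P_\pm$ are nonzero. Moreover,
$$P_\pm^*A_1P_\pm=A_1P_\mp P_\pm=0,\qquad P_\pm^*A_2P_\pm=A_1P_\mp CP_\pm=0.\tag{6}$$

*Step 2: a block form.* Give $H_+$ and $H_-$ the inherited inner products, and form their external orthogonal sum. The map $J:H_+\oplus H_-\to H$, $J(e_+,e_-)=e_++e_-$, is bounded and invertible. By (6),
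$$J^*\ell(A)J=tI+N(\ell),\qquad N(\ell)=\begin{pmatrix}0&T(\ell)^*\\T(\ell)&0\end{pmatrix},$$
where $T(\ell):H_+\to H_-$ depends real-linearly on $\ell$.

The self-adjoint operator $N(\ell)$ anticommutes with $\operatorname{diag}(I,-I)$. Its spectrum is therefore symmetric about $0$, and
$$\ell(A)\ge0\iff\|T(\ell)\|\le t.\tag{7}$$

Let $\beta(\ell)=\inf_{\|w\|=1}\|N(\ell)w\|$. This is a continuous function of $\ell$, and both $\beta(\ell)$ and $-\beta(\ell)$ belong to the spectrum of $N(\ell)$. For $\ell\in\Lambda_U$ the operator $tI+N(\ell)$ is invertible by (5), so $\beta(\ell)\ne|t|$.

The set $\Lambda_U$ is connected, being a continuous image of $U\times(\mathbb R^2\setminus\{0\})$. It contains functions with $t=0$, and for these $\beta(\ell)>0$. We conclude that
$$\beta(\ell)>|t|\qquad\text{for all }\ell\in\Lambda_U.\tag{8}$$

*Step 3: the ellipses.* For a unit vector $e\in H_+$, define the real quadratic form
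$$B_e(\ell)=t^2-\|T(\ell)e\|^2.$$
By (5) and (7), it is nonnegative on $\Lambda_K^+$. We have $\|T(\ell)e\|=\|N(\ell)(e,0)\|\ge\beta(\ell)$, so by (8) it is negative on $\Lambda_U$. By Lemma 4.5, $B_e$ is a positive multiple of the form of an admissible ellipse. In particular, $K_U^{\mathrm{inv}}\ne\emptyset$.

Now let $\ell>0$ on $K_U^{\mathrm{inv}}$. Then $t=\ell(0)>0$, and $B_e(\ell)>0$ for every unit vector $e\in H_+$. Hence $\|T(\ell)\|\le t$, and $\ell(A)\ge0$ by (7).

By Lemma 4.6, $u_\theta\cdot K_U^{\mathrm{inv}}$ is a compact interval. Apply the last conclusion to $\ell=s-u_\theta\cdot x$ with $s$ to the right of this interval, and to $\ell=u_\theta\cdot x-s$ with $s$ to its left. It follows that the interval contains $\operatorname{spec}A_\theta$. ∎

**Proof of Theorem 4.1.** Compactness and convexity were shown in Lemma 4.6.

Let $E=c+M^{1/2}\{|x|\le1\}$ be admissible. We use the classical distribution $f_E$ given by
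$$\hat f_E(\xi)=e^{-ic\cdot\xi}\cos\sqrt{\xi\cdot M\xi}.$$
For the unit disc, it is the time derivative at time $1$ of the fundamental solution of the wave equation. It vanishes outside the closed disc and equals $-(2\pi)^{-1}(1-|x|^2)^{-3/2}$ inside. By an affine change of variables, $\operatorname{supp}f_E=E$ in general.

By (1), $\mathcal R_\theta f_E$ consists of two point masses of weight $1/2$ at the endpoints of the interval $u_\theta\cdot E$. These points are not in $u_\theta\cdot U$. So $f_E\in\mathcal N(U,K)$, which proves the inclusion "$\supset$".

For the converse, let $f\in\mathcal N(U,K)$ be nonzero, and assume first that it is continuous. Since $Z_U$ is open, $\operatorname{supp}\mathcal Rf\subset Z_K\setminus Z_U$. Theorem 4.3(a) and Lemma 4.7 give
$$\operatorname{supp}\mathcal R_\theta f\subset u_\theta\cdot K_U^{\mathrm{inv}}\qquad\text{for all }\theta.$$
By the support theorem, $\operatorname{supp}f\subset K_U^{\mathrm{inv}}$.

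If $f$ is a distribution, let $f_\varepsilon$ be its convolution with a mollifier supported in the disc of radius $\varepsilon$. For small $\varepsilon$ we have $f_\varepsilon\in\mathcal N(U_\varepsilon,K_\varepsilon)$, where
$$U_\varepsilon=\{x:\operatorname{dist}(x,\mathbb R^2\setminus U)>\varepsilon\},\qquad K_\varepsilon=\{x:\operatorname{dist}(x,K)\le\varepsilon\}.$$
Let $x\in\operatorname{supp}f$. Since $f_\varepsilon\to f$, there are points $x_\varepsilon\in\operatorname{supp}f_\varepsilon$ with $x_\varepsilon\to x$. By the continuous case, there are ellipses $E_\varepsilon$ with $x_\varepsilon\in E_\varepsilon$ and $U_\varepsilon\subset E_\varepsilon\subset K_\varepsilon$. A subsequence converges to an admissible ellipse containing $x$. ∎

**Proof of Corollary 4.2.** If such an $f$ exists, apply Theorem 4.1 with $U=D_0$ and $K=\operatorname{conv}\operatorname{supp}f\subset D$.

Conversely, let $D_0\subset E\subset D$. Choose an ellipse $E'\subset D$ with $E\subset\operatorname{int}E'$. Convolving $f_{E'}$ with a mollifier of small support gives the required function.

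If $\overline D$ is an ellipse and $\overline{D_0}\subset D$, a slightly shrunken copy of $\overline D$ lies between $D_0$ and $D$. If the conjecture holds for all $D_0$, let $D_0$ increase to $D$. The corresponding ellipses converge to $\overline D$, so $\overline D$ is an ellipse. ∎

## 5. Reconstruction from interior data

The method of Section 2 turns out to be available in every case of uniqueness.

**Theorem 5.1.** *The following statements are equivalent.*

(a) *There is no ellipse $E$ with $U\subset E\subset K$.*

(b) *$\mathcal N(U,K)=\{0\}$.*

(c) *There is a quenching weight for $(U,K)$.*

*If they hold, then (3) recovers all moments of any $f\in L^1$ supported in $K$ from its interior data.*

**Proof.** The equivalence of (a) and (b) is contained in Theorem 4.1.

Suppose that (c) fails. Then $S\ne\emptyset$. Consider the space of real continuous even functions on $S$. Its subspace $\{\operatorname{Re}\Psi:\Psi\in\mathcal A\}$ does not meet the open convex cone of strictly negative functions. By the Hahn–Banach and Riesz theorems, some positive symmetric measure $\nu\ne0$ on $S$ annihilates this subspace.

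Since $i\mathcal A=\mathcal A$, the measure $\nu$ annihilates $\mathcal A$. Lemma 4.4 with $G=1$ gives a pencil with $\Sigma(A)\subset S$. Lemma 4.7 then gives an admissible ellipse, so (a) fails.

Suppose that (a) fails, and let $E$ be admissible. Then $\mathcal R_\theta f_E\,\mathrm d\theta$ is a nonzero positive measure on $S$. It annihilates $\mathcal A$, because (2) also holds for compactly supported distributions. So no element of $\mathcal A$ has strictly negative real part on $S$, and (c) fails. ∎

The weight depends only on $U$ and $K$. Once a degree is fixed, the condition $\operatorname{Re}\Psi\le-1$ on $S$ is a system of linear inequalities for finitely many coefficients.

## 6. Discussion

**General data sets.** Theorem 4.3 is not restricted to interior data. Let $\Gamma\subset Z$ be any closed symmetric set of measured lines, and let $D$ be a bounded convex domain. There is a nonzero $f\in C_c^\infty(D)$ with $\mathcal Rf=0$ near $\Gamma$ if and only if some pencil satisfies $\Sigma(A)\subset Z_D\setminus\Gamma$. The support condition on $f$ follows from the support theorem, since a compact subset of $Z_D$ lies in $Z_X$ for a compact convex $X\subset D$.

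For example, uniqueness in limited angle tomography corresponds to the fact that $\operatorname{spec}A_\theta$ is never empty. This is consistent with [11], because curvelets do not have compact support.

**Bands of width zero.** For $U=\operatorname{int}K$, the missing lines are the supporting lines of $K$. Theorem 4.1 then says that they carry the Radon transform of a nonzero compactly supported distribution only if $K$ is an ellipse. This is the planar case of Boman's theorem [6, 7].

**Higher dimensions.** Consider integrals over the hyperplanes that meet $U\subset\mathbb R^n$. Suppose that, for some two-dimensional subspace $P$, no ellipse lies between the orthogonal projections of $U$ and $K$ onto $P$. By compactness, the same holds for all nearby subspaces.

If $f$ is supported in $K$ and has vanishing data, Theorem 4.1 shows that its projections onto all these subspaces vanish. Then $\hat f$ vanishes on an open set, and $f=0$. So uniqueness holds, for instance, for the cubes $U=(-a,a)^n$ and $K=[-1,1]^n$ with $a>1/\sqrt2$. If an ellipsoid lies between $U$ and $K$, the construction of $f_E$ shows that uniqueness fails. We do not decide the cases in between.

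**Conditioning.** The factor $e^{\tau\Psi}$ in (3) is exponentially large on some of the measured lines. Our results concern exact data, and they are compatible with the microlocal description of invisible singularities in [18].

**Related work.** The closest earlier results are those of Boman [6, 7], which also start from the moment conditions. The wedge in Section 2.1 is the moment version of the bow-tie spectrum of a sinogram [19]. Suppressing unknown data by an exponential factor is Carleman's device from complex analysis [3].

The shift argument in Lemma 4.4 follows the operator models of distinguished varieties due to Agler and McCarthy [1] and to Pal and Shalit [17]. Theorem 4.3(a) may be viewed as a non-algebraic counterpart of the Helton–Vinnikov theorem [14]. The identities (6) are standard in the theory of indefinite inner products [5]. Finally, admissible ellipses play a role similar to that of admissible hyperboloids in the Jost–Lehmann–Dyson representation [10].

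## 7. Examples

### 7.1. Regular polygons

Let $K$ be a regular $m$-gon centred at the origin, and let $U=\lambda\operatorname{int}K$ with $0<\lambda\le1$. If an admissible form exists, its average over the rotation group of $K$ is admissible as well. By Lemma 4.5, the average belongs to a disc centred at the origin. Such a disc fits between $U$ and $K$ exactly when $\lambda\le\cos(\pi/m)$. Hence the interior problem is uniquely solvable if and only if $\lambda>\cos(\pi/m)$.

| $K$ | Uniqueness holds exactly for | Area ratio of $U$ to $K$ |
|---|---|---|
| triangle | $\lambda>1/2$ | more than $1/4$ |
| square | $\lambda>1/\sqrt2$ | more than $1/2$ |
| hexagon | $\lambda>\sqrt3/2$ | more than $3/4$ |

In particular, the constant in Theorem 3.1 is sharp.

The same averaging applies to any convex body $K=-K$. In that case uniqueness holds exactly when $1/\lambda$ is smaller than the Banach–Mazur distance between $K$ and the disc.

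### 7.2. Circular fields of view

If $U$ is a disc contained in $K$, then $\overline U$ is admissible and uniqueness fails. The data may still determine part of $f$. No ellipse in $K$ contains a corner of $K$, and $K_U^{\mathrm{inv}}$ is compact. So $f$ is always determined near every corner of $K$.

For a concrete case, let $U$ be the unit disc and let $K=[-1,1]\times[-b,b]$ with $b\ge1$. An admissible ellipse is tangent to the vertical sides of $K$ at $(\pm1,0)$. It is therefore centred at the origin, with horizontal semi-axis $1$ and vertical semi-axis between $1$ and $b$. Consequently,
$$K_U^{\mathrm{inv}}=\{x:x_1^2+x_2^2/b^2\le1\}.$$
The data determine $f$ outside this ellipse, and on no open set that meets it.

## 8. Summary & Concluding remarks

Ellipses are the only source of non-uniqueness in the planar interior problem. If none fits between the region of interest and the support, the data determine the object, and (3) recovers its moments. Otherwise the undetermined region is exactly the union of the ellipses that fit. Boman's conjecture therefore fails for every convex domain that is not an ellipse.

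The proofs use the moment conditions in the sinogram domain, where the invisible atoms can be multiplied. This leads to the description of sinogram supports by operator pencils. A sharp geometric criterion in dimension three and higher remains open.

## References

[1] J. Agler, J. E. McCarthy, Distinguished varieties, Acta Math. 194 (2005), 133–153.

[2] M. Agranovsky, J. Boman, A. Koldobsky, V. Vassiliev, V. Yaskin, Algebraically integrable bodies and related properties of the Radon transform, in: Harmonic Analysis and Convexity, De Gruyter, 2023.

[3] L. Aizenberg, Carleman's Formulas in Complex Analysis, Kluwer, 1993.

[4] R. F. V. Anderson, The Weyl functional calculus, J. Funct. Anal. 4 (1969), 240–267.

[5] J. Bognár, Indefinite Inner Product Spaces, Springer, 1974.

[6] J. Boman, A hypersurface containing the support of a Radon transform must be an ellipsoid. I: The symmetric case, J. Geom. Anal. 31 (2021), 2726–2741.

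[7] J. Boman, A hypersurface containing the support of a Radon transform must be an ellipsoid. II: The general case, J. Inverse Ill-Posed Probl. 29 (2021), 351–367.

[8] M. Courdurier, F. Noo, M. Defrise, H. Kudo, Solving the interior problem of computed tomography using a priori knowledge, Inverse Problems 24 (2008), 065001.

[9] L. L. Dines, On the mapping of quadratic forms, Bull. Amer. Math. Soc. 47 (1941), 494–498.

[10] F. J. Dyson, Integral representations of causal commutators, Phys. Rev. 110 (1958), 1460–1464.

[11] J. Frikel, Sparse regularization in limited angle tomography, Appl. Comput. Harmon. Anal. 34 (2013), 117–141; arXiv:1109.0385.

[12] C. Hamaker, K. T. Smith, D. C. Solmon, S. L. Wagner, The divergent beam X-ray transform, Rocky Mountain J. Math. 10 (1980), 253–283.

[13] S. Helgason, Integral Geometry and Radon Transforms, Springer, 2011.

[14] J. W. Helton, V. Vinnikov, Linear matrix inequality representation of sets, Comm. Pure Appl. Math. 60 (2007), 654–674.

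[15] J. Ilmavirta, K. Mönkkönen, Unique continuation of the normal operator of the X-ray transform and applications in geophysics, Inverse Problems 36 (2020), 045014.

[16] F. Natterer, The Mathematics of Computerized Tomography, Teubner, 1986.

[17] S. Pal, O. M. Shalit, Spectral sets and distinguished varieties in the symmetrized bidisc, J. Funct. Anal. 266 (2014), 5779–5800.

[18] E. T. Quinto, Singularities of the X-ray transform and limited data tomography in $\mathbb R^2$ and $\mathbb R^3$, SIAM J. Math. Anal. 24 (1993), 1215–1225.

[19] P. A. Rattey, A. G. Lindgren, Sampling the 2-D Radon transform, IEEE Trans. Acoust. Speech Signal Process. 29 (1981), 994–1002.

[20] J. Yang, H. Yu, M. Jiang, G. Wang, High-order total variation minimization for interior tomography, Inverse Problems 26 (2010), 035013.
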